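\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{theorem}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\K}{\mathcal K}

\begin{document}
\title{Solvable shadows of attracting laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a hyperbolic surface of finite type, and let $S_d$ be the cover corresponding to the $d$-th derived subgroup of $\pi_1(S)$. We prove that lifts of two simple closed geodesics to $S_5$ cross at most once. Thus one solvable cover, whose derived length depends neither on the curves nor on the surface, turns all geometric intersection numbers into algebraic ones. We then show that a pseudo-Anosov map stretches every nonzero class in $H_1(S_8)$ at the rate of its dilatation, and that the rescaled iterates converge to the attracting lamination in the sense of intersection numbers. As an application, a pseudo-Anosov map of a closed surface is determined by its action on a solvable quotient of derived length ten.
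\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of finite type with $\chi(S)<0$, other than the thrice punctured sphere, and let $\pi=\pi_1(S)$. Under iteration of a pseudo-Anosov map $f$, every simple closed curve grows at the rate of the dilatation $\lambda$ and converges to the attracting lamination. Homology sees only part of this, because crossings of opposite signs cancel. When $S$ is punctured and $f$ has finite order on $H_1(S)$, Hadari \cite{Had1} described the part that is visible in the universal abelian cover. It is a rational polytope, which he called the homological shadow of the lamination. Here we continue up the derived series, and answer the following questions.

\begin{enumerate}
\item Is there a single solvable cover in which algebraic intersection numbers compute the geometric intersection numbers of all simple curves?
\item Do arbitrary homology classes of such a cover see the dilatation and the attracting lamination?
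\item How much of $f$ is remembered by its action on a solvable quotient of $\pi$?
\end{enumerate}

\subsection{Two examples}
Let $S$ have genus two and one puncture, with standard generators $a,b,a',b'$. The Dehn twist $T$ about $c=[a,b]$ satisfies
$$T^N(aa')=c^Nac^{-N}a'.$$
The prefixes of this word have a bounded number of images in $\BZ^4$. One step further up the derived series the powers of $c$ become distinct, and the twisting is visible.

One extra step is not always enough. Suzuki \cite{Su1,Su2} found two intersecting simple closed curves whose lifts to the universal abelian cover all have algebraic intersection number zero. They give nontrivial mapping classes that act trivially on the second derived quotient of $\pi$. The normal subgroup of all such classes contains a pseudo-Anosov element $f$, by \cite{Iv}. A lift of $f$ acts trivially on the homology of the universal abelian cover. The word $f^N(a)$ has about $\lambda^N$ prefixes, but by \cite{Had1} they have only $O(N^4)$ images in $\BZ^4$.

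One might expect such examples at every level of the derived series. We will show that they stop at a level which is the same for all surfaces.

\subsection{Derived covers and flux}
Put $\pi^{(0)}=\pi$ and $\pi^{(d+1)}=[\pi^{(d)},\pi^{(d)}]$. Let $S_d\to S$ be the cover corresponding to $\pi^{(d)}$, and let $Q_d=\pi/\pi^{(d)}$ be its deck group. Homology has integer coefficients, a dot denotes algebraic intersection number, and $i$ denotes geometric intersection number. For $\xi,\eta\in H_1(S_d)$ define the finite sum
$$I(\xi,\eta)=\sum_{q\in Q_d}|q\xi\cdot\eta| .$$

Let $f$ be pseudo-Anosov. Normalize its attracting and repelling measured foliations so that the product of their transverse measures has mass one. We will see that for $d\ge5$ their regular leaves lift to properly embedded lines in $S_d$. The transverse measures then give a measure $d\ell$ on the set of lifted attracting leaves and a measure $dm$ on the set of lifted repelling leaves. The \emph{fluxes} of $\xi\in H_1(S_d)$ are
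$$\|\xi\|_+=\int|\xi\cdot\ell|\,d\ell,\qquad \|\xi\|_-=\int|\xi\cdot m|\,dm .$$

\subsection{The main theorems}
Fix a complete hyperbolic metric of finite area on $S$.

\begin{theorem}\textbf{One Crossing.}\label{cross}
Let $d\ge5$. Let $\alpha$ be a simple closed geodesic, or more generally a leaf of a compactly supported measured lamination. Let $\beta$ be any complete simple geodesic. Then a lift of $\alpha$ and a lift of $\beta$ to $S_d$ cross at most once. In particular, distinct simple closed geodesics satisfy
$$i(\alpha,\beta)=\sum|\tilde\alpha\cdot\tilde\beta| ,$$
where the sum is over the $Q_d$-orbits of pairs of lifts $(\tilde\alpha,\tilde\beta)$.
\end{theorem}

The next theorem concerns all homology classes of the cover. These need not come from simple curves.

\begin{theorem}\textbf{Convergence To The Lamination.}\label{conv}
Let $f$ be pseudo-Anosov with dilatation $\lambda$, let $d\ge8$, and let $\tilde f$ be a lift of $f$ to $S_d$. For all nonzero $\xi,\eta\in H_1(S_d)$,
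$$\lim_{k\to\infty}\lambda^{-k}I(\tilde f^k\xi,\eta)=\|\xi\|_-\,\|\eta\|_+>0 .$$
\end{theorem}

This is the homological form of Thurston's asymptotic formula for $i(f^k\alpha,\beta)$ \cite{FLP}. Its proof also leads to an answer to the third question.

\begin{theorem}\textbf{The Shadow Determines The Map.}\label{rigid}
Let $f$ and $g$ be pseudo-Anosov homeomorphisms of closed surfaces $S$ and $S'$. Suppose that an isomorphism
$$\pi_1(S)/\pi_1(S)^{(10)}\longrightarrow \pi_1(S')/\pi_1(S')^{(10)}$$
carries the outer automorphism induced by $f$ to the one induced by $g$. Then $f$ and $g$ are conjugate by a homeomorphism.

In particular, among closed orientable fibered hyperbolic $3$-manifolds with first Betti number one, the quotient $G/G^{(11)}$ of the fundamental group $G$ determines the manifold.
\end{theorem}

Hadari asked for the images in $\BZ^n$ of the subwords of $f^N(x)$. For simple $x$ and for the fifth derived quotient, the answer is that the prefixes are as far apart as they are in the free group.

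\begin{corollary}\label{words}
Suppose $S$ is punctured. Choose a basis of $\pi$ dual to disjoint geodesic arcs that join punctures and cut $S$ into one ideal polygon. Then every cyclically reduced word that represents a simple closed geodesic is a geodesic word in the free solvable group $\pi/\pi^{(5)}$.
\end{corollary}

\begin{corollary}\label{irred}
Let $f,d,\tilde f$ be as in Theorem \ref{conv}, and let $\K$ be the skew field of fractions of $\BZ Q_d$. No positive power of $\tilde f$ preserves a proper nonzero subspace of $\K\otimes_{\BZ Q_d}H_1(S_d)$.
\end{corollary}

In the language of \cite{Co}, the localized Alexander modules of a hyperbolic fibered knot are simple from order eight on.

\subsection{Comparison with earlier work}
Finite covers cannot replace $S_d$ in Theorem \ref{conv}. Hadari \cite{Had2}, for surfaces with boundary, and Liu \cite{Liu1}, in general, proved that some lift of $f$ to a finite cover has a homological eigenvalue off the unit circle. However, McMullen \cite{McM} proved that if the foliations have an interior singularity of odd order, then the homological spectral radii of all finite covers are bounded away from $\lambda$. Theorem \ref{conv} shows that this gap closes in one solvable cover, and for every nonzero class.

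Crossings of a given pair of curves can be detected homologically in finite covers that depend on the pair; see Scott \cite{Sc} and Boggi--Zalesskii \cite{BZ}. Malestein and Putman \cite{MP} bounded the depth of a loop in the derived series by a multiple of the logarithm of its self-intersection number. Their bound gives a version of Theorem \ref{cross} in which $d$ grows with $i(\alpha,\beta)$. The point of Theorem \ref{cross} is that $d$ is constant. Theorem \ref{rigid} may be compared with Liu's theorem that the finite quotients of its group determine a finite-volume hyperbolic $3$-manifold up to finitely many possibilities \cite{Liu2}.

We use several known ideas. Passing to derived covers to remove crossings comes from \cite{MP}. Isolating extremal crossings with an ordering of the deck group goes back to Bigelow \cite{Big}, and is close to the use of vertices of shadows in \cite{Had2}. The last step of Theorem \ref{rigid} follows the pattern of Handel's global shadowing \cite{Han}. The new ingredient behind all three theorems is Lemma \ref{top}.

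We do not know the least levels at which the theorems hold. The second example shows that Theorems \ref{cross} and \ref{conv} fail for $d=1$. Our arguments use the surface, and do not apply to non-geometric automorphisms of free groups. For instance, if $1\ne w\in\langle b,c\rangle^{(5)}$, then the primitive word $aw$ in $\langle a,b,c\rangle$ violates the conclusion of Corollary \ref{words}.

\section{Background and Notation}

\subsection{Derived covers and orders}
We define $\Sigma_d$ as above for any connected oriented surface $\Sigma$, possibly of infinite type. Then $(\Sigma_d)_e=\Sigma_{d+e}$. A loop in $\Sigma_d$ lifts to a loop in $\Sigma_{d+1}$ exactly when it is null-homologous.

The first homology of an oriented surface is torsion-free. So the deck group of $\Sigma_d$ is an iterated extension of torsion-free abelian groups. It is therefore torsion-free, and it has a total order invariant under right multiplication. Its integral group ring is an Ore domain \cite[\S2]{COT}.

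A null-homologous loop has algebraic intersection number zero with every proper map of a line.

\subsection{Simple loops}
The following fact appears in \cite{MP}. We recall the proof.

\begin{lemma}\label{simple}
A simple closed curve in $\Sigma$ that is not null-homotopic does not lift to a loop in $\Sigma_2$.
\end{lemma}

\begin{proof}
We may assume that the curve $c$ is null-homologous, so that it bounds a compact subsurface of positive genus. Map the fundamental group of this subsurface to the integral Heisenberg group, sending the generators of one handle to the standard generators and killing the other handles. Then $c$ maps to a generator of the center.

If the other side of $c$ is compact, it has positive genus, and we extend the map in the same way. Otherwise we map its fundamental group to the center, using intersection numbers with a proper ray that starts on $c$. Thus $c$ survives in a metabelian group.
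\end{proof}

\subsection{Geodesic laminations}\label{lam}
The mapping class group acts minimally on the sphere of projective measured laminations \cite{FLP}, and $S$ contains a simple closed geodesic that is nonzero in $H_1(S)$. Hence every compactly supported measured lamination is a projective limit of pairwise distinct, homologically nontrivial simple closed geodesics. Their lengths tend to infinity. Every lift to $\BH^2$ of a leaf of the lamination is a limit of lifts of these geodesics.

\subsection{Pseudo-Anosov maps}\label{pa}
We give $S$ the singular flat metric of area one in which the attracting foliation is horizontal and the repelling foliation is vertical. Then $f$ multiplies horizontal lengths by $\lambda$ and vertical lengths by $\lambda^{-1}$. Cone angles at singular points of $S$ are at least $3\pi$. We regard all the prongs at a singular point as forming one leaf. A leaf is \emph{regular} if it does not run into a singular point or a puncture. We use the following standard facts \cite{FLP,Lev}.

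\begin{enumerate}
\item[(P1)] There are no closed leaves, and no leaf segment has both ends at singular points or punctures. So every leaf is a tree, and its lifts to any cover project bijectively onto it. All but countably many leaves are regular.
\item[(P2)] Both foliations are minimal and uniquely ergodic. If $J$ is a vertical segment, then a horizontal segment of length $L$ meets $J$ in $(|J|+o(1))L$ points, uniformly as $L\to\infty$. The same holds with the directions exchanged.
\item[(P3)] In the universal cover, a horizontal leaf and a vertical leaf meet at most once. Every proper line in a leaf has the same endpoints at infinity as a lift of a simple hyperbolic geodesic. If the leaf is regular, this geodesic is a leaf of a compactly supported measured lamination. If a regular leaf crosses a line in a leaf of the other foliation, then the corresponding geodesics cross.
\end{enumerate}

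Let $\overline{S_d}$ be the metric completion of $S_d$, for $d\ge2$. By Lemma \ref{simple}, peripheral loops have infinite order in $Q_d$. So small neighborhoods of the punctures lift to half-planes, and the completion adds a cone point to each of these. It follows that $H_1(S_d)\to H_1(\overline{S_d})$ is an isomorphism. By (P1), the leaves of $\overline{S_d}$ are still trees.

A \emph{flat rectangle} is a continuous map from a Euclidean rectangle to $\overline{S_d}$ that, away from the vertical sides, is a direction-preserving local isometry into the nonsingular part of $S_d$. We allow height zero.

\section{Proofs of the Main Theorems}

\subsection{Proof of Theorem \ref{cross}}

\subsubsection{Labels}
Let $\Sigma$ be a complete oriented hyperbolic surface, possibly of infinite type. Let $\alpha\subset\Sigma$ be a properly embedded geodesic line. Let $\beta$ be an embedded compact geodesic segment that is not contained in $\alpha$. Then $\alpha\cap\beta$ is finite.

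Let $Q$ be the deck group of $\Sigma_2$, with a right-invariant order. Fix lifts $\tilde\alpha$ and $\tilde\beta$ to $\Sigma_2$. The lines $q\tilde\alpha$, $q\in Q$, are pairwise disjoint, and so are the segments $q\tilde\beta$. For $x\in\alpha\cap\beta$, let $\tilde x$ be its lift to $\tilde\beta$. Define the \emph{label} $h(x)\in Q$ by
$$\tilde x\in h(x)\tilde\alpha .$$

\begin{lemma}\label{adjacent}
Two points of $\alpha\cap\beta$ that are consecutive along $\alpha$ have different labels.
\end{lemma}

\begin{proof}
The arcs of $\alpha$ and $\beta$ between the two points form a simple closed curve. It is not null-homotopic, because distinct geodesics of $\BH^2$ meet at most once. If the labels were equal, it would lift to a loop in $\Sigma_2$, contrary to Lemma \ref{simple}.
\end{proof}

\subsubsection{Loops that close up at the top}

\begin{lemma}\label{top}
Suppose that both endpoints of $\beta$ lie on $\alpha$, and that both have the largest label $h_+$. Let $\kappa$ be the loop formed by $\tilde\beta$ and the arc of $h_+\tilde\alpha$ joining its endpoints. Then $\kappa$ is nonzero in $H_1(\Sigma_2)$.
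\end{lemma}

\begin{proof}
Choose a point $x$ with the smallest label $h_-$. By Lemma \ref{adjacent} we have $h_-<h_+$, so $x$ is an interior point of $\beta$. For each of the two directions along $\alpha$, we construct a proper ray that leaves $\tilde x$ in that direction and never meets $\kappa$ again. The two rays form a proper line that crosses $\kappa$ exactly once, which proves the lemma.

If $\alpha$ does not meet $\beta$ again in the given direction, take the corresponding half of $h_-\tilde\alpha$.

Otherwise, let $y$ be the next point of $\alpha\cap\beta$ in that direction. By Lemma \ref{adjacent} we have $h(y)>h_-$. Put $g=h_-h(y)^{-1}$. Right-invariance gives $g<1$, and then
\begin{equation}\label{down}
g^jq<q\qquad\text{for all } q\in Q \text{ and } j\ge1 .
\end{equation}
Let $\sigma$ be the path that follows $h_-\tilde\alpha$ from $\tilde x$ to $g\tilde y$, and then follows $g\tilde\beta$ from $g\tilde y$ to $g\tilde x$. Our ray is the concatenation of $\sigma,\,g\sigma,\,g^2\sigma,\dots$. It is proper because $g$ has infinite order.

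The pieces of the ray that cover arcs of $\beta$ lie in the segments $g^j\tilde\beta$ with $j\ge1$. These are disjoint from $\tilde\beta$. They meet only the lines $g^jh(z)\tilde\alpha$ with $z\in\alpha\cap\beta$, and $g^jh(z)<h_+$ by \eqref{down}. So these pieces miss $\kappa$.

The pieces that cover arcs of $\alpha$ lie in the lines $g^jh_-\tilde\alpha$ with $j\ge0$. By \eqref{down}, none of these is $h_+\tilde\alpha$. The interior of such a piece misses every lift of $\beta$, because $x$ and $y$ are consecutive. Its endpoints lie on $g^j\tilde\beta$ and $g^{j+1}\tilde\beta$. So these pieces meet $\kappa$ only at $\tilde x$.
\end{proof}

\subsubsection{Crossing a proper line}

\begin{prop}\label{line}
A lift of $\alpha$ and a lift of $\beta$ to $\Sigma_4$ meet at most once.
\end{prop}

\begin{proof}
Suppose they meet at two points, and replace $\beta$ by the subsegment between them. Then $\beta$ and an arc of $\alpha$ form a loop $\kappa$ that lifts to a loop in $\Sigma_4$. In particular, the endpoints of $\beta$ have the same label $h_0$. By Lemma \ref{adjacent}, the labels are not all equal. Reversing the order of $Q$ if necessary, we may assume that the largest label $h_+$ differs from $h_0$.

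Lift $\kappa$ to a loop $\hat\kappa$ in $\Sigma_3$ that contains a lift $\hat\beta$ of $\tilde\beta$. Choose $x$ with $h(x)=h_+$. Let $\hat\alpha$ be the lift of $\alpha$ that crosses $\hat\beta$ over $x$.

Suppose $\hat\alpha$ meets $\hat\beta$ again, over a point $y$. Then $h(y)=h_+$, so Lemma \ref{top} applies to the subsegment of $\beta$ between $x$ and $y$. The loop in that lemma is nonzero in $H_1(\Sigma_2)$. But it lifts to a loop in $\hat\alpha\cup\hat\beta\subset\Sigma_3$, which is a contradiction.

So $\hat\alpha$ crosses $\hat\beta$ exactly once. It misses the rest of $\hat\kappa$, which lies over $h_0\tilde\alpha$. Hence $\hat\kappa$ is nonzero in $H_1(\Sigma_3)$, and cannot lift to a loop in $\Sigma_4$.
\end{proof}

\subsubsection{Passing from proper lines to laminations}
Theorem \ref{cross} follows from the next statement about the universal cover.

\begin{prop}\label{upstairs}
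Let $\alpha$ and $\beta$ be as in Theorem \ref{cross}, with lifts $\ell$ and $m$ to $\BH^2$. If $1\ne n\in\pi^{(5)}$, then $m$ does not cross both $\ell$ and $n\ell$.
\end{prop}

\begin{proof}
Suppose it does. Crossing is an open condition. By \S\ref{lam}, we may perturb $\ell$ so that $\alpha$ becomes a simple closed geodesic that is nonzero in $H_1(S)$. The stabilizer of $\ell$ then meets $\pi^{(1)}$ trivially. So $\ell$ and $n\ell$ are disjoint, and they project to the same properly embedded line in $S_1$.

Consider the segment of $m$ between $\ell$ and $n\ell$. If $\beta$ is not closed, this segment embeds in $S$. If $\beta$ is closed, use \S\ref{lam} to approximate $m$ by lifts of simple closed geodesics whose lengths tend to infinity. The segment keeps bounded length, so it eventually embeds in $S$.

In either case we obtain a properly embedded line and an embedded segment in $\Sigma=S_1$, with lifts to $\Sigma_4=S_5$ that meet twice. This contradicts Proposition \ref{line}.
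\end{proof}

If lifts of $\alpha$ and $\beta$ to $S_d$ crossed twice, then a lift of $\beta$ to $\BH^2$ would cross two lifts of $\alpha$ that differ by a nontrivial element of $\pi^{(d)}$. This proves the first assertion of Theorem \ref{cross}. For distinct closed geodesics, the $i(\alpha,\beta)$ points of $\alpha\cap\beta$ correspond to the $Q_d$-orbits of crossing points in $S_d$. By the first assertion, these correspond to the orbits of crossing pairs of lifts, and each such pair has algebraic intersection number $\pm1$. \qed

\subsubsection{Proof of Corollary \ref{words}}
The graph dual to the lifted arcs in $S_4$ is the Cayley graph of $Q_4$. Our word $w$ is the cutting sequence of a simple closed geodesic. The segment of this geodesic between two letters of $w$ is embedded. By Proposition \ref{line}, applied with $\Sigma=S$, the path of $w$ in the Cayley graph therefore uses $|w|$ different edges.

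Let $w'$ be a word with the same image in $Q_5$. Then $w'w^{-1}$ traces a null-homologous loop in the graph. So $w'$ uses each of these edges, and $|w'|\ge|w|$. (This description of free solvable groups by flows is standard; see \cite{MRUV}.) \qed

\subsection{Proof of Theorem \ref{conv}}
From now on we work in the flat metric of \S\ref{pa}. Each statement below has a counterpart with the two directions exchanged, obtained by replacing $f$ with $f^{-1}$.

\subsubsection{Bigons and quadrilaterals}

\begin{lemma}\label{bigon}
If $d\ge5$, then a regular leaf of $S_d$ meets each leaf of the other foliation at most once.
\end{lemma}

\begin{proof}
Suppose a regular leaf meets a leaf of the other foliation twice. Lift the arc of the second leaf between the two points to the universal cover, and extend it to a proper line in its leaf. This line crosses two lifts of the regular leaf that differ by a nontrivial element of $\pi^{(d)}$. By (P3), this contradicts Proposition \ref{upstairs}.
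\end{proof}

A compact subset of $S_d$ is covered by finitely many flat rectangles, and a regular vertical leaf passes through each of them at most once. So regular vertical leaves are properly embedded. Each horizontal segment also parametrizes injectively the regular vertical leaves that it meets, and two such parametrizations differ locally by isometries. This defines the measure $dm$. The measure $d\ell$ is defined in the same way.

\begin{lemma}\label{quad}
Let $d\ge7$. Let $\ell,\ell'$ be regular horizontal leaves of $S_d$, and let $m_1\ne m_2$ be regular vertical leaves that meet both of them. Then the quadrilateral formed by the four leaves bounds a flat rectangle.
\end{lemma}

\begin{proof}
If $\ell=\ell'$, this follows from Lemma \ref{bigon}, with a rectangle of height zero. So assume $\ell\ne\ell'$, and project to $S_5$.

The projection is injective on each leaf. If $m_1$ and $m_2$ had the same image, that image would meet the image of $\ell$ twice. So their images are distinct, and likewise those of $\ell$ and $\ell'$. By Lemma \ref{bigon}, the quadrilateral projects to a simple closed curve in $S_5$.

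This curve lifts to $S_7=(S_5)_2$, so it bounds a disk by Lemma \ref{simple}. In the Gauss--Bonnet formula for the disk, each corner contributes at most $\pi/2$, and each singular point contributes a negative amount. Hence the disk is a Euclidean rectangle.
\end{proof}

\subsubsection{Paths with no flux}
A path is \emph{rectilinear} if it consists of finitely many horizontal and vertical sides, and the horizontal ones lie on regular leaves. Every path is homotopic to a rectilinear one, fixing the endpoints.

For a path $c$ in $S_d$ with $d\ge5$, put $\|c\|_-=\int|c\cdot m|\,dm$. This depends only on the homology class of $c$ relative to its endpoints. If $c$ is rectilinear, it is at most the horizontal length of $c$.

\begin{lemma}\label{cut}
Let $d\ge7$, and let $c$ be a rectilinear path in $S_d$ with at most $M$ horizontal sides. These sides can be cut into at most $2M^2$ intervals, grouped into classes, so that:
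\begin{enumerate}
\item any two intervals in a class are the horizontal sides of a flat rectangle;
\item almost every vertical leaf meets at most one class.
\end{enumerate}
Choose an oriented interval $J_r$ in the $r$-th class. Let $n_r$ be the number of intervals in that class, counted with the sign with which $c$ runs parallel to $J_r$. Then
$$\|c\|_-=\sum_r|n_r|\,|J_r| .$$
\end{lemma}

\begin{proof}
Let $h_1,h_2,\dots$ be the horizontal sides. Let $E_{ij}$ be the set of points of $h_i$ whose vertical leaf is regular and meets $h_j$. Suppose $E_{ij}$ has more than one point. By Lemma \ref{quad}, it is then the set of points with regular vertical leaf in some interval of $h_i$. Taking the union of the rectangles given by that lemma, we see that $\overline{E_{ij}}$ and $\overline{E_{ji}}$ are the horizontal sides of a flat rectangle.

Cut each $h_i$ at the endpoints of the intervals $\overline{E_{ij}}$. Define the \emph{type} of a point with regular vertical leaf to be the set of sides that this leaf meets. Ignoring countably many points, the pieces of $h_i$ are the maximal intervals on which the type is constant. The type depends only on the leaf. So the rectangle above carries each piece in $\overline{E_{ij}}$ into a piece in $\overline{E_{ji}}$, and by symmetry onto it. Put two pieces in the same class if they are related in this way.

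This gives (1) and (2). Almost every leaf through $J_r$ meets each interval of its class exactly once, so its algebraic intersection number with $c$ is $\pm n_r$.
\end{proof}

For $d\ge8$ and $a,b\in S_d$, choose a path from $a$ to $b$, project it to a path $c$ in $S_{d-1}$, and put
$$D_-(a,b)=\|c\|_- .$$
This does not depend on the path, because loops in $S_d$ are null-homologous in $S_{d-1}$. It is a continuous pseudometric, bounded by the horizontal length of any rectilinear path from $a$ to $b$. Define $D_+$ in the same way, using the horizontal leaves. If $\gamma$ is a lift of $f^k$, then
\begin{equation}\label{scale}
D_-(\gamma a,\gamma b)=\lambda^kD_-(a,b),\qquad D_+(\gamma a,\gamma b)=\lambda^{-k}D_+(a,b).
\end{equation}

\begin{lemma}\label{noflux}
\begin{enumerate}
\item If $d\ge7$ and $0\neq\xi\in H_1(S_d)$, then $\|\xi\|_->0$.
\item Let $d\ge8$ and $a,b\in S_d$. Suppose that $S$ is closed, or that the vertical leaf of $a$ is regular. If $D_-(a,b)=0$, then $b$ lies on the vertical leaf of $a$.
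\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a rectilinear path in $S_e$, with $e\ge7$ and $\|c\|_-=0$. In Lemma \ref{cut}, all the $n_r$ vanish. Push each interval across a rectangle onto the representative of its class. This shows that $c$ is homologous in $\overline{S_e}$ to a sum of vertical arcs.

The vertical leaves are trees. So this sum is zero if $c$ is a loop, and otherwise it is the arc joining the endpoints of $c$ in a vertical leaf. Since $H_1(S_e)=H_1(\overline{S_e})$, this proves (1).

For (2), take $e=d-1$, and let $c$ be the projection of a path from $a$ to $b$. By hypothesis the vertical arc, which may be a point, lies in $S_{d-1}$. Together with $c$ it forms a null-homologous loop. Hence its lift starting at $a$ ends at $b$.
\end{proof}

\subsubsection{Crossings do not cancel}
Fix $d\ge8$. Represent $\xi$ and $\eta$ by rectilinear loops $A$ and $B$ that avoid the singular points. Slide the sides slightly so that they all lie on regular leaves, and so that the images in $S$ of these leaves lie in distinct $f$-orbits. Then for every lift $\gamma$ of a power of $f$, the loops $\gamma A$ and $B$ meet transversally and away from their corners. Points of $A$ and $B$ will mean points of their parametrizing circles.

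Call a point $a$ on a horizontal side of $A$ \emph{generic} if its vertical leaf $m_a$ is regular and contains no corner of $A$. Let $n(a)$ be the number of points of $A$ on $m_a$. It is finite by Lemma \ref{bigon}. Define generic points $b$ on the vertical sides of $B$, their horizontal leaves $\ell_b$, and the numbers $n(b)$ in the same way. All but countably many points of these sides are generic.

\begin{lemma}\label{grid}
Generic points $a\in A$ and $b\in B$ have open neighborhoods $U_a$ and $V_b$ in their sides with the following properties.
\begin{enumerate}
\item The numbers $n(x)$ and $|\xi\cdot m_x|$ are constant on the generic points $x$ of $U_a$. The corresponding statement holds for $V_b$.
\item For each pair $a,b$, the following holds for all large $k$. If $\gamma$ is a lift of $f^k$ and $\gamma U_a$ meets $V_b$, then $\gamma A$ and $B$ cross exactly $n(a)n(b)$ times, and
$$|\gamma\xi\cdot\eta|=|\xi\cdot m_a|\,|\eta\cdot\ell_b| .$$
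\end{enumerate}
\end{lemma}

\begin{proof}
Take a compact segment of $m_a$ that contains the $n(a)$ points of $A$ on $m_a$. Thicken it to a flat rectangle $R$ of small width $2\epsilon$. Around those points, $A$ contains open horizontal intervals $J_1,\dots,J_{n(a)}$ that cross $R$ from side to side.

The rest of $A$ is compact and misses $m_a$. By Lemma \ref{noflux}(2), there is $\delta>0$ such that $D_-(a,\cdot)\ge2\delta$ on it. Let $U_a$ be the open interval of radius $\min(\epsilon/2,\delta)$ about $a$. Then
\begin{equation}\label{near}
x\in U_a,\ \ x'\in A,\ \ D_-(x,x')<\delta\quad\Longrightarrow\quad x'\in\textstyle\bigcup_i J_i .
\end{equation}
In particular, for generic $x\in U_a$ the leaf $m_x$ meets $A$ only in the $J_i$. By Lemma \ref{bigon} it meets each of them exactly once. This proves (1) for $U_a$. Construct $R'$, $J'_j$, $\delta'$ and $V_b$ from $b$ in the same way.

Now suppose $\gamma x=y$, with $x\in U_a$ and $y\in V_b$. The rectangle $\gamma R$ extends horizontally at least $\lambda^k\epsilon/2$ on both sides of $y$, and its height tends to zero as $k\to\infty$. The rectangle $R'$ is fixed, and extends vertically a definite distance on both sides of $y$. So for large $k$, the rectangle $\gamma R$ passes through $R'$ from one vertical side to the other. Every $\gamma J_i$ then crosses every $J'_j$, and by Lemma \ref{bigon} it does so only once.

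Let $s_i,s'_j\in\{\pm1\}$ record the directions of $J_i$ in $R$ and of $J'_j$ in $R'$. Up to a common sign, the crossing of $\gamma J_i$ with $J'_j$ has sign $s_is'_j$. These crossings therefore contribute
$$\pm\Big(\sum_is_i\Big)\Big(\sum_js'_j\Big)=\pm(\xi\cdot m_a)(\eta\cdot\ell_b).$$

It remains to show that there are no other crossings. Suppose $\gamma x'=y'$, with $x'\in A$ and $y'\in B$. By \eqref{scale},
\begin{align*}
D_-(x,x')&=\lambda^{-k}D_-(y,y')\le\lambda^{-k}\operatorname{length}(B),\\
D_+(y,y')&=\lambda^{-k}D_+(x,x')\le\lambda^{-k}\operatorname{length}(A).
\end{align*}
For large $k$ these are less than $\delta$ and $\delta'$. By \eqref{near} and its counterpart for $B$, we get $x'\in\bigcup J_i$ and $y'\in\bigcup J'_j$.
\end{proof}

\subsubsection{Counting the crossings}
A \emph{crossing at time $k$} is a triple $(\gamma,a,b)$, where $\gamma$ is a lift of $f^k$, $a\in A$, $b\in B$ and $\gamma a=b$. Let $N(\gamma)$ be the number of crossings with a given $\gamma$. The lifts of $f^k$ are the maps $q\tilde f^k$ with $q\in Q_d$. Hence
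\begin{equation}\label{weights}
I(\tilde f^k\xi,\eta)=\sum_{(\gamma,a,b)}\frac{|\gamma\xi\cdot\eta|}{N(\gamma)},
\end{equation}
and each summand lies in $[0,1]$.

Crossings at time $k$ correspond bijectively to intersections in $S$ between the images of $\tilde f^kA$ and $B$. The vertical sides of $A$ shrink, so they account for $O(1)$ crossings. Let $U\subset A$ be a horizontal interval and $V\subset B$ a vertical interval. By (P2), the number of crossings with $a\in U$ and $b\in V$ is
$$(|U|\,|V|+o(1))\lambda^k .$$

For generic points put $w(a)=|\xi\cdot m_a|/n(a)$ and $w'(b)=|\eta\cdot\ell_b|/n(b)$. Fix $\epsilon>0$. Choose finitely many disjoint intervals, each contained in some $U_a$, that cover all but $\epsilon$ of the horizontal length of $A$. Do the same for the vertical sides of $B$.

By Lemma \ref{grid}, for large $k$ a crossing between two chosen intervals contributes to \eqref{weights} the product of the constant values of $w$ and $w'$ on them. There are $O(\epsilon)\lambda^k$ other crossings. Letting $k\to\infty$ and then $\epsilon\to0$ gives
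$$\lim_{k\to\infty}\lambda^{-k}I(\tilde f^k\xi,\eta)=\int w(a)\,da\int w'(b)\,db .$$
The first integral counts each leaf $m_a$ exactly $n(a)$ times, so it equals $\|\xi\|_-$. Likewise the second equals $\|\eta\|_+$. Both are positive by Lemma \ref{noflux}(1) and its counterpart. \qed

\subsubsection{Proof of Corollary \ref{irred}}
Put $\langle\xi,\eta\rangle=\sum_q(\xi\cdot q\eta)\,q\in\BZ Q_d$. This form is linear in $\xi$ and conjugate-linear in $\eta$. It extends to the finite-dimensional space $\K\otimes H_1(S_d)$.

Suppose $W$ is a proper nonzero subspace preserved by $\tilde f^r$. Orthogonality to $W$ imposes only $\dim W$ linear conditions, so some nonzero vector is orthogonal to $W$. Clearing denominators, we find nonzero $\xi,\eta\in H_1(S_d)$ such that $\xi$ maps into $W$ and $\eta$ is orthogonal to $W$. Then $I(\tilde f^{rk}\xi,\eta)=0$ for all $k\ge0$, contrary to Theorem \ref{conv}. \qed

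\subsection{Proof of Theorem \ref{rigid}}
Let $\Gamma_d\cong Q_d\rtimes\BZ$ be the group of all lifts to $S_d$ of powers of $f$. A lift of $f^k$ has \emph{degree} $k$. For $d\le10$, the hypothesis identifies $\Gamma_d$ with the corresponding group for $g$, preserving degrees. Thus $\Gamma_d$ acts on both $S_d$ and $S'_d$. We will construct an equivariant homeomorphism $S'_8\to S_8$.

For a compact subset $K$ of $S_9$ or of $S'_9$, put
$$P(K)=\{\gamma\in\Gamma_9:\deg\gamma\ge0,\ \gamma K\cap K\ne\emptyset\}.$$
This set has finitely many elements of each degree.

\subsubsection{Orbit segments are detected by homology}

\begin{lemma}\label{transfer}
For every compact $K\subset S_9$ there is a compact $K'\subset S'_9$ with $P(K)\subset P(K')$. The same holds with $S$ and $S'$ exchanged.
\end{lemma}

\begin{proof}
Fix nonzero $\xi,\eta\in H_1(S_9)$. By Lemmas \ref{noflux} and \ref{grid}, there are a horizontal interval $U$ and a vertical interval $V$ with the following property: $\gamma\xi\cdot\eta\ne0$ whenever $\gamma$ has large degree and $\gamma U$ meets $V$.

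We first transfer the intersection numbers to $S'$. Since $H_1(S_9)=\pi^{(9)}/\pi^{(10)}$, the hypothesis gives a $\Gamma_9$-equivariant isomorphism $H_1(S_9)\to H_1(S'_9)$, which we write as $\zeta\mapsto\zeta'$. Represent $\eta$ by a cycle missing the lifts of the base point of $S$. For $p\in\pi$, let $\tilde p$ be the lift of $p$ starting at the base point of $S_9$. Then
$$p\longmapsto\sum_{q\in Q_9}(\tilde p\cdot q\eta)\,q$$
is a crossed homomorphism $\pi\to\BZ Q_9$. It factors through $Q_{10}$. It therefore defines a class in $H^1(\pi_1(S');\BZ Q_9)=H^1_c(S'_9)$. By Poincar\'e duality, we obtain $\eta^*\in H_1(S'_9)$ such that
$$\zeta\cdot\eta=\zeta'\cdot\eta^*\qquad\text{for all }\zeta\in H_1(S_9).$$
Choose loops $A'$ and $B'$ that represent $\xi'$ and $\eta^*$.

By (P2) there is $L$ such that every vertical segment of length $L$ in $S_9$ meets the middle third of a $Q_9$-translate of $U$, and every horizontal segment of length $L$ meets a $Q_9$-translate of $V$.

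Let $\gamma$ have large degree, and suppose that $x$ and $\gamma x$ lie in $K$. Join $x$ by a vertical segment of length at most $L$ to a point $y$ in the middle third of some $qU$. Then $\gamma y$ is within $L$ of $K$, and $\gamma qU$ contains a horizontal segment of length $L$ starting at $\gamma y$. So $\gamma qU$ meets some $q'V$ within $2L$ of $K$. The elements $q$ and $q'$ belong to a finite set $E\subset Q_9$ that is independent of $\gamma$.

It follows that $(q'^{-1}\gamma q)\xi\cdot\eta\ne0$, and hence $(q'^{-1}\gamma q)\xi'\cdot\eta^*\ne0$. So $\gamma qA'$ meets $q'B'$. Take $K'=\bigcup_{q\in E}q(A'\cup B')$, and enlarge it to accommodate the finitely many elements of $P(K)$ of small degree.
\end{proof}

\subsubsection{Controlling the middle of an orbit segment}
The flat rectangles in covers of $S$ have area bounded by a constant $C_0$. Indeed, a lift of a power of $f$ carries any rectangle of positive height to one of the same area whose sides have ratio at most $\lambda$. The shorter side is then bounded, because every point of the closed surface $S$ is within bounded distance of a singular point.

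\begin{lemma}\label{coarse}
Let $c$ be a rectilinear path in $S_8$ with at most $M$ sides and with vertical length $t$. The distance between its endpoints is at most $\|c\|_-+t+4M^2\sqrt{C_0}$.
\end{lemma}

\begin{proof}
Let $F$ be the distance from the initial point of $c$. For an oriented interval $J$, let $F(J)$ be the increment of $F$ along $J$. If $J$ and $J'$ are the horizontal sides of a flat rectangle, oriented in the same direction, then
$$|F(J)-F(J')|\le2\min(\text{width},\text{height})\le2\sqrt{C_0}.$$
Apply this to the at most $2M^2$ intervals of Lemma \ref{cut}. The total increment of $F$ along the horizontal sides is then at most $\sum_r|n_r||J_r|+4M^2\sqrt{C_0}$. The vertical sides contribute at most $t$.
\end{proof}

\begin{lemma}\label{middle}
For every compact $K\subset S_9$ there is a compact $K_1\subset S_8$ with the following property. If $\gamma_1,\gamma_2\in P(K)$, then $\gamma_1K\cap\gamma_2^{-1}K$ projects into $K_1$.
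\end{lemma}

\begin{proof}
By compactness there are $M$ and $C$ such that any two points of $K$ are joined by a rectilinear path with at most $M$ sides and length at most $C$. Choose
$$a\in K\cap\gamma_1K,\qquad b\in K\cap\gamma_2^{-1}K,\qquad z\in\gamma_1K\cap\gamma_2^{-1}K.$$
We have $D_-(a,b)\le C$. Since $b,z\in\gamma_2^{-1}K$, equation \eqref{scale} gives $D_-(b,z)\le C$. Hence $D_-(a,z)\le2C$.

Since $a,z\in\gamma_1K$, they are joined by a rectilinear path with at most $M$ sides and vertical length at most $C$. Apply Lemma \ref{coarse} to its projection. The images of $a$ and $z$ in $S_8$ are at distance at most $3C+4M^2\sqrt{C_0}$.
\end{proof}

\subsubsection{Constructing the conjugacy}
An \emph{itinerary} is a sequence $(\gamma_k)_{k\in\BZ}$ in $\Gamma_8$ with $\deg\gamma_k=k$. A point $z$ of $S_8$ or $S'_8$ \emph{follows} it if the set $\{\gamma_kz\}$ is bounded. Every point follows some itinerary. If a point follows both $(\gamma_k)$ and $(\gamma'_k)$, then the elements $\gamma'_k\gamma_k^{-1}$ lie in a finite subset of $Q_8$. The two itineraries are then followed by the same points, in both surfaces.

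\begin{lemma}\label{unique}
An itinerary is followed by at most one point of $S_8$, and by at most one point of $S'_8$.
\end{lemma}

\begin{proof}
Suppose $z,z'\in S_8$ follow the same itinerary. Letting $k\to\pm\infty$ in \eqref{scale} gives $D_-(z,z')=D_+(z,z')=0$. By Lemma \ref{noflux}(2), the two points are joined by an arc in a vertical leaf. By Lemma \ref{bigon}, each regular horizontal leaf of $S_7$ meets the projection of this arc at most once. So the length of the arc equals $D_+(z,z')$, which is zero. The argument for $S'_8$ is the same.
\end{proof}

Fix a compact set $K'_0\subset S'_9$ whose $Q_9$-translates cover $S'_9$. Use Lemma \ref{transfer} to choose a compact $K\subset S_9$ with $P(K'_0)\subset P(K)$, and let $K_1$ be given by Lemma \ref{middle}.

Given $x\in S'_8$, choose a lift $\hat x\in S'_9$, and elements $\gamma_k\in\Gamma_9$ of degree $k$ with $\gamma_k\hat x\in K'_0$. Then $\gamma_l\gamma_k^{-1}\in P(K)$ whenever $k\le l$. In particular, for every $N$ there is $z_N\in S_9$ such that $\gamma_{-N}z_N$ and $\gamma_Nz_N$ lie in $K$. For $|k|\le N$ we have
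$$\gamma_kz_N\in(\gamma_k\gamma_{-N}^{-1})K\cap(\gamma_N\gamma_k^{-1})^{-1}K ,$$
so $\gamma_kz_N$ projects into $K_1$. The projections of the $z_N$ therefore have a limit point $z\in S_8$, and $\gamma_kz\in K_1$ for all $k$.

Define $\Theta(x)=z$. By Lemma \ref{unique}, this is the only point of $S_8$ that follows the same itineraries as $x$. This description shows that $\Theta$ is $\Gamma_8$-equivariant. It also shows that the same construction, with $S$ and $S'$ exchanged, gives an inverse of $\Theta$.

To prove continuity, let $x_j\to x$, and choose convergent lifts $\hat x_j\to\hat x$. For each $k$, only finitely many elements occur as the $\gamma_k$ chosen for some $\hat x_j$. Given any subsequence, we may thus pass to a further one along which each $\gamma_k$ is eventually constant and $\Theta(x_j)$ converges to a point $z$. The limiting elements satisfy $\gamma_k\hat x\in K'_0$ and $\gamma_kz\in K_1$ for all $k$. So $z=\Theta(x)$. Hence $\Theta$ is continuous, and by symmetry so is its inverse.

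Dividing by $Q_8$, we obtain a homeomorphism $S'\to S$ that conjugates $g$ to $f$.

Finally, let $G$ be the group of a closed orientable fibered hyperbolic $3$-manifold with first Betti number one. The monodromy is pseudo-Anosov. The fiber group $\pi$ is the preimage in $G$ of the torsion subgroup of $G/G^{(1)}$, and $G^{(11)}\subset\pi^{(10)}$. So $G/G^{(11)}$ determines the group $\pi/\pi^{(10)}$, together with the outer action of the monodromy up to inversion. By the first part of the theorem, it determines the monodromy up to conjugacy and inversion, and hence the manifold. \qed

\end{document}
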